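# The Space Complexity of Estimating Matching Size in Dynamic Streams

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, up to polylogarithmic factors, the space needed to estimate the maximum matching size of an $n$-vertex graph within a factor $\alpha$, in one pass over edge insertions and deletions. For every $1\le\alpha\le\sqrt n$ it is
$$\widetilde\Theta\left(\frac{n^2}{\alpha^5}+\frac{n^{3/2}}{\alpha^3}\right).$$
This improves both the $\widetilde O(n^2/\alpha^4)$ upper bound and the $\Omega(n/\alpha^2)$ lower bound of Assadi, Khanna and Li. In particular, every constant-factor approximation needs $\Omega(n^2/\log^6 n)$ bits. The general lower bound uses parallel edges. For $\alpha\le n^{1/7}/\log^2 n$ we also prove it for streams whose graph is simple at all times.

## 1. Introduction

A *dynamic stream* is a sequence of $n^{O(1)}$ edge insertions and deletions on the vertex set $[n]$ in which no edge multiplicity ever becomes negative. It is *simple* if multiplicities always lie in $\{0,1\}$. Let $\mu$ be the maximum matching size of the final graph. An *$\alpha$-estimator* reads the stream once and outputs a number in $[\mu/\alpha,\mu]$ with probability at least $2/3$. The notation $\widetilde O,\widetilde\Theta$ hides powers of $\log n$.

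### Previous results

*Finding* an $\alpha$-approximate matching takes $\widetilde\Theta(n^2/\alpha^3)$ space [AKLY16, CCE+16, DK20, AS22]. Those lower bounds rely on the algorithm having to output edges.

For *estimating the size*, the best bounds I know of are due to Assadi, Khanna and Li [AKL17]:

- $\widetilde O(n^2/\alpha^4)$ bits suffice.
- $\Omega(n/\alpha^2)$ bits are necessary.
- $n^{2-O(\varepsilon)}$ bits are necessary for $\alpha=1+\varepsilon$.

These bounds leave open even whether a large constant factor is achievable in $\widetilde O(n)$ space. Recent progress concerns other settings, such as bounded arboricity [McG26], random-order streams [RO26] and non-adaptive queries [Sha26].

### New results

**Theorem 1.** For $1\le\alpha\le\sqrt n$ there is an $\alpha$-estimator using $\widetilde O(n^2/\alpha^5+n^{3/2}/\alpha^3)$ bits. It is a linear sketch with polynomial-time decoding.

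**Theorem 2.** Every $\alpha$-estimator uses at least
$$\Omega\left(\frac{n^2}{\alpha^5\log^6 n}+\frac{n^{3/2}}{\alpha^3}\right)-O(\log n)$$
bits, even on bipartite streams of length $O(n^5\log n)$.

**Theorem 3.** For $\alpha\le n^{1/7}/\log^2 n$, every $\alpha$-estimator for simple streams uses $\Omega(n^2/(\alpha^5\log^6 n))$ bits. This holds even if the graph is bipartite and all insertions precede all deletions.

By Theorems 1 and 2, the best approximation factor achievable in $\widetilde O(n)$ space is $\widetilde\Theta(n^{1/5})$. The same bounds hold for estimating minimum vertex cover size, which lies between $\mu$ and $2\mu$. I do not determine the complexity for simple streams outside the range of Theorem 3.

### Ideas and credit

The lower bounds start from the key idea of Kallaugher, Kapralov and Price [KKP18], developed for subgraph counting. The hidden information is shared additively among several players, so that the players' biases multiply in the referee's posterior. A "weights" inequality then shows that the players cannot all be biased in the same places.

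We use this idea to prove that the acceptance probability of any small-space algorithm has exponentially small mixed differences under sparse random changes of the graph (Lemma 6). Along suitable families of random graphs it is therefore close to a low-degree polynomial, and moment matching fools such polynomials.

Several other ingredients have precedents:

- Additive shares are used for streaming in [HLY19].
- Deleting a large random submatrix is an idea of Dark and Konrad [DK20]. Lemma 5 is an entropy version of their Augmented Bi-Index bound.
- Peeling, and padding degrees with a few hubs, appear in [PR07, KMNT20].
- Moment matching is familiar from support-size estimation [RRSS09].
- Theorem 3 needs an XOR lemma for one-way communication (compare [Yu22]). We prove one with the stable-law method of Marcinkiewicz and Zygmund [MZ39].

## 2. The algorithm

### 2.1 Recovering a sparse submatrix after erasures

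**Lemma 4.** Fix $A,S\subseteq[n]$ and integers $K_1,K_2\ge1$. There is a linear sketch of $O(K_1K_2\log n)$ bits with the following property.

After the stream, the decoder receives $F_A\subseteq A$ and $F_S\subseteq S$, chosen independently of the sketch's coins. Let $E'$ be the set of adjacent pairs in $(A\setminus F_A)\times(S\setminus F_S)$. With probability at least $1-n^{-5}$, the decoder outputs either $E'$ or "overflow". It outputs $E'$ whenever $|F_A|\le K_1$, $|F_S|\le K_2$, and $E'$ has at most $K_1$ nonempty rows, each with at most $K_2$ entries.

*Proof.* Work modulo a prime of polynomial size that exceeds $n^{10}$ and the stream length. Let $Z$ be the multiplicity matrix on $A\times S$, and let $\xi$ be a random field element. For $0\le i<3K_1$ and $0\le j<3K_2$, store
$$\sum_{u,v} Z_{uv}u^iv^j\qquad\text{and}\qquad\sum_{u,v} Z_{uv}u^iv^j\xi^{un+v}.$$
Report overflow if $F_A$ or $F_S$ is too large. Otherwise put
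$$Z'_{uv}=Z_{uv}\prod_{x\in F_A}(u-x)\prod_{y\in F_S}(v-y).$$
The support of $Z'$ is $E'$. Linear combinations of the stored values give $\sum Z'_{uv}u^iv^j$ for $i<2K_1$ and $j<2K_2$. They also give the fingerprint $\sum Z'_{uv}\xi^{un+v}$.

Reed–Solomon syndrome decoding recovers a $K$-sparse vector from its first $2K$ power sums. For each $j$, use it to recover the vector $(\sum_v Z'_{uv}v^j)_u$. Then use it to recover each nonzero row. Under the stated sparsity conditions this finds $Z'$.

Report overflow if decoding fails or the candidate has the wrong fingerprint. The candidate does not depend on $\xi$. A wrong candidate passes only if $\xi$ is a root of a fixed nonzero polynomial of degree at most $2n^2$. ∎

### 2.2 Proof of Theorem 1

If $\alpha=O(\log n)$, store the whole graph. So assume $\alpha\ge C\log n$ for a large constant $C$.

It suffices to give, for each $k\le n$, a test that with probability at least $0.8$ says "large" when $\mu\ge k$ and "small" when $\mu\le k/\alpha$. Amplify it by majority vote and run it for all powers of two. Output $k/\alpha$ for the largest $k$ declared large, or $0$ if there is none. This is a $2\alpha$-estimator, and we rescale $\alpha$.

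**Peeling.** A *$p$-sample* contains each vertex with probability $p$, with $C\log n$-wise independence. It can be stored in $O(\log^2 n)$ bits. By limited-independence Chernoff bounds [SSS95], the following hold with probability $1-n^{-10}$ for any fixed set of $d$ vertices: the sample meets it in $O(pd+\log n)$ vertices, and in at least one vertex if $pd\ge C\log n$.

Let $e(U)$ count the adjacent unordered pairs inside $U$. Let $\operatorname{peel}(U,S)$ be the set of vertices of $U$ with no neighbor in $S\cap U$. Suppose the graph has a vertex cover of size at most $\tau$, and let $U'=\operatorname{peel}(U,S)$ for a $p$-sample $S$. Then
$$\mathbb E|U\setminus U'|\le 2p\,e(U),\qquad \mathbb E\,e(U')\le \tau/p. \tag{1}$$
The first inequality is a union bound. For the second, a cover vertex with $d\ge1$ neighbors in $U$ survives with probability at most $1/(pd)$, by Chebyshev's inequality. Also, with high probability $U'$ induces maximum degree $O(\log n/p)$.

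**The test.** Put $\tau=2k/\alpha$ and $L=\lceil\log_2 n\rceil$. Round the following rates up to powers of two:
$$a=\frac{200}{\alpha},\qquad b=\min\left\{1,\ \frac{10^6}{\alpha^2}+\frac{10}{\sqrt k}\right\}.$$
Independently draw a $p_i$-sample $S_i$ with $p_i=2^{i-L}b$ for each $0\le i\le L$, an $a$-sample $S^*$, and a $b$-sample $B$. Define
$$V_0=[n],\qquad V_{i+1}=\operatorname{peel}(V_i,S_i)\ \ (i\le L),\qquad V^*=\operatorname{peel}(V_{L+1},S^*).$$
Say "large" if
$$|B\setminus V^*|\ge bk/4\qquad\text{or}\qquad e(B\cap V^*)\ge b^2k/4. \tag{2}$$

**Implementation.** Write $S_{L+1}=B$ and $p_{L+1}=b$. For $0\le i\le L+1$, let
$$A_i=S^*\cup B\cup\bigcup_{i<j\le L}S_j.$$
Keep an independent sketch from Lemma 4 for each pair $(A_i,S_i)$, with
$$K_1=\lceil C'(1+(a+b)\tau)\log^2n\rceil,\qquad K_2=\lceil C'(1+b\tau)\log^2n\rceil,$$
where $C'$ is a large constant.

Decode the sketches in order, erasing the vertices outside $V_i$ in sketch $i$. For $i\le L$, sketch $i$ reveals $A_i\setminus V_{i+1}$. Since $A_i=A_{i+1}\cup S_{i+1}$, this supplies the erasures for the next sketch.

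The last sketch reveals all edges between $(S^*\cup B)\cap V_{L+1}$ and $B\cap V_{L+1}$. These determine both quantities in (2). If any sketch overflows, say "large".

**Space.** Since $k\le n$ and $\alpha\le\sqrt n$, we have $K_1=\widetilde O(n/\alpha^2)$ and $K_2=\widetilde O(n/\alpha^3+\sqrt n/\alpha)$. Their product is the claimed bound.

**The case $\mu\ge k$.** Either at least $k/2$ vertices lie outside $V^*$, or $V^*$ contains a matching of size $k/2$. If $b=1$, then (2) holds. Otherwise $b^2k\ge100$. Since $B$ is independent of $V^*$, Chebyshev's inequality gives (2) with probability at least $0.92$. An overflow also gives the right answer.

**The case $\mu\le k/\alpha$.** There is a vertex cover of size at most $\tau$. By (1) and $p_0\le1/n$, we have $\mathbb E\,e(V_i)\le2\tau/p_i$ for all $i\le L+1$. Applying (1) again gives
$$\mathbb E|[n]\setminus V^*|\le4\tau(L+1)+4a\tau/b\le k/100,\qquad \mathbb E\,e(V^*)\le\tau/a\le k/100.$$
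By Markov's inequality, (2) holds with probability at most $0.08$.

It remains to rule out overflow. The set $V_i$ is independent of $(A_i,S_i)$, and each vertex lies in $A_i$ with probability at most $a+3b$. So sketch $i$ has, in expectation:

- $O((a+b)\tau L)$ erased rows;
- $O(b\tau L)$ erased columns;
- at most $2(a+3b)p_i\,\mathbb E\,e(V_i)=O((a+b)\tau)$ surviving pairs.

With high probability $V_i$ induces maximum degree $O(\log n/p_i)$, so every surviving row has $O(\log n)$ entries. Markov's inequality and a union bound over $i$ bound the overflow probability by $0.05$. ∎

## 3. Small space forces small mixed differences

From now on $n$ is large, and graphs are bipartite with $n$ *rows* and $n$ *columns*. This changes only constants. We identify a $0/1$ matrix with a set of *cells*. For a signed measure, $\|\cdot\|_1$ is its total absolute mass. Entropy, written $\operatorname{Ent}$, is in nats, so Pinsker's inequality reads $\|P-Q\|_1^2\le2\,\mathrm{KL}(P\|Q)$.

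Fix an $\alpha$-estimator with $s$ bits of memory and free random bits. Put
$$\beta=\frac1{10^4\alpha}.$$
Say that the algorithm *accepts* if its output is at least $n/(20\alpha)$.

A *pattern* $W$ is a set of rows and columns. A cell is *visible* if neither its row nor its column is in $W$. We write $X|_W$ for the restriction of a matrix $X$ to the visible cells. An *$\eta$-random* pattern contains each row and each column independently with probability $\eta$.

**Lemma 5 (weights).** Let $X\in\{0,\dots,M-1\}^{n\times n}$ be random, with $\operatorname{Ent}(X)\ge n^2\ln M-D$. There are weights $w_e(W)\ge0$, depending only on the law of $X$, such that:

1. For $\eta$-random $W$, we have $\sum_e\mathbb E\,w_e(W)\le D/\eta^2$.
2. Let $W'\supseteq W$, and let $T$ be a set of cells. Let $P$ be the law of $X|_{W'}$. Let $Q$ be the law obtained from it by replacing the entries in $T$ with fresh uniform entries. Then $\|P-Q\|_1^2\le2\sum_{e\in T}w_e(W)$.

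*Proof.* Remove the row and column of $e$ from $W$, and let $U_e$ be the resulting set of visible cells other than $e$. Define
$$w_e(W)=\ln M-\operatorname{Ent}(X_e\mid X_{U_e}).$$

Let $K$ be the set of cells whose row and column are both in $W$. If $e\in K$, then $U_e\cap K=\emptyset$. Hence
$$\sum_{e\in K}w_e(W)\le\sum_{e\in K}\bigl(\ln M-\operatorname{Ent}(X_e\mid X_{K^c})\bigr)\le |K|\ln M-\operatorname{Ent}(X_K\mid X_{K^c})\le D.$$
The event $e\in K$ has probability $\eta^2$ and is independent of $w_e(W)$. Taking expectations proves part 1.

For part 2, let $U$ be the visible set of $W'$. Then
$$\mathrm{KL}(P\|Q)=|T\cap U|\ln M-\operatorname{Ent}(X_{T\cap U}\mid X_{U\setminus T}).$$
Since $U\setminus\{e\}\subseteq U_e$, the chain rule bounds this by $\sum_{e\in T}w_e(W)$. Apply Pinsker's inequality. ∎

**The stream.** Fix $r=O(\log n)$, and put $M=n^3$ and $\eta=\beta/(2r)$. Given $H\in\{0,1\}^{n\times n}$, generate a stream as follows.

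1. Draw independent uniform matrices $X^1,\dots,X^{2r}\in\{0,\dots,M-1\}^{n\times n}$. In phase $i$, insert $X^i_e$ copies of each cell $e$.
2. Draw independent $\eta$-random patterns $W^1,\dots,W^{2r}$, and let $W$ be their union.
3. Put $Y=\sum_iX^i-H$. In a fixed order, change the multiplicity of each visible cell $e$ by $-Y_e$, using unit updates.

This is a valid stream of length $O(n^5\log n)$. Its final graph equals $H$ on the visible cells. Let $\Phi(H)$ be the probability that the algorithm accepts.

An *$r$-cube of density $\rho$* is a random family of $0/1$ matrices
$$H(z)=H(0)+\sum_{j=1}^r z_jR_j,\qquad z\in\{0,1\}^r,$$
together with mutually independent random sets $T_j\supseteq\operatorname{supp}R_j$ such that $\Pr[e\in T_j]\le\rho$ for every cell $e$. The matrix $H(0)$ may depend on the $T_j$ arbitrarily. The *mixed difference* of $\Phi$ on the cube is
$$\mathbb E\sum_z(-1)^{|z|}\Phi(H(z)).$$

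**Lemma 6.** Put $D=s\ln2+10\ln n$. On every $r$-cube of density $\rho$, the mixed difference of $\Phi$ has absolute value at most
$$\left(\frac{4\rho D}{\eta^2}+\frac6n\right)^r+2^{r+1}r\,n^{-10}.$$

*Proof.* Fix the algorithm's coins, and condition on its states at the ends of the $2r$ phases. The $X^i$ remain independent. Each is uniform on the set of matrices that lead from the previous state to the next one.

There are at most $2^s$ next states. So each of these sets has density below $e^{-D}$ with probability at most $2^se^{-D}=n^{-10}$. These events account for the additive error term. Fix states for which none of them occurs, and let $w^i$ be the weights of Lemma 5 for $X^i$.

Now also fix the patterns and the outcome of the cube, which are independent of the states. Let $P_i$ be the law of $X^i|_W$. Acceptance is a function of $Y|_W$, whose law is a translate of $P_1*\dots*P_{2r}$.

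Let $\nabla_jP$ denote $P$ minus its translate by $-R_j|_W$. The alternating sum over $z$ of the laws of $Y|_W$ is a translate of the convolution of the $r$ signed measures $\nabla_j(P_{2j-1}*P_{2j})$. The alternating sum of acceptance probabilities is therefore at most
$$\prod_{j=1}^r\|\nabla_j(P_{2j-1}*P_{2j})\|_1 \tag{3}$$
in absolute value.

Consider factor $j$. For $i\in\{2j-1,2j\}$, write $P_i=Q_i+E_i$, where $Q_i$ is $P_i$ with the entries in $T_j$ replaced by fresh uniform ones. Lemma 5 gives
$$\|E_i\|_1^2\le2I_i,\qquad I_i:=\sum_{e\in T_j}w^i_e(W^i).$$
The entries of $R_j$ lie in $\{-1,0,1\}$ and vanish outside $T_j$. Hence $\|\nabla_jQ_i\|_1\le2n^2/M=2/n$. Expand
$$P_{2j-1}*P_{2j}=Q_{2j-1}*P_{2j}+E_{2j-1}*Q_{2j}+E_{2j-1}*E_{2j}.$$
Factor $j$ is then at most
$$\frac6n+2\|E_{2j-1}\|_1\|E_{2j}\|_1\le\frac6n+2(I_{2j-1}+I_{2j}).$$

With the states fixed, the right side depends only on $(T_j,W^{2j-1},W^{2j})$. These triples are independent across $j$. By Lemma 5, the right side has expectation at most $6/n+4\rho D/\eta^2$. Taking the expectation of (3) proves the lemma. ∎

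## 4. Hard distributions: proof of Theorem 2

Call a distribution on $H$ *small* if its expected minimum vertex cover size is at most $2\beta n$. Call it *large* if it is a mixture of distributions with independent cells in which, with probability $1-o(1)$, some submatrix with at least $0.9n$ rows and $0.9n$ columns has all cell probabilities at least $1/n$.

**Lemma 7.** The expectation of $\Phi$ under a large distribution exceeds its expectation under a small one by at least $0.3$. The same holds if each visible cell of $H$ appears in the final graph only with probability $1/2$, independently.

*Proof.* In the small case, $W$ together with a cover of $H$ covers the final graph, so $\mathbb E\mu\le4\beta n$. With probability at least $0.99$ we have $\mu\le400\beta n<n/(20\alpha)$. The acceptance probability is at most $1/3+0.01$.

In the large case, with probability $1-o(1)$, at least $n/2$ rows and $n/2$ columns of the submatrix are outside $W$. Its visible cells appear independently, each with probability at least $1/(2n)$. Match its rows greedily. While fewer than $n/4$ are matched, the next row is matched with probability at least $1-e^{-1/8}>1/9$. So $\mu\ge n/20$ with probability $1-o(1)$, and the acceptance probability is at least $2/3-o(1)$. ∎

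### 4.1 The bound $n^{3/2}/\alpha^3$

Assume $\beta^2n\ge1$, since otherwise the bound is trivial. Take $r=2$, so that $\eta=\beta/4$.

Independently make each row and column *heavy* with probability $\beta$, and *light* otherwise. Put
$$\ell_u=\frac{\mathbf 1[u\text{ light}]}{1-\beta},\qquad h_u=\frac{\mathbf 1[u\text{ heavy}]}{\beta}.$$
For $\lambda\in[0,1]$, include each cell $(u,v)$ in $H$ independently with probability
$$\frac{\lambda(\ell_u\ell_v+h_uh_v)+(1-\lambda)(\ell_uh_v+h_u\ell_v)}{n}.$$
At $\lambda=0$ the heavy vertices form a cover, so the distribution is small. At $\lambda=1$ the light rows and columns show that it is large. Let $\psi(\lambda)=\mathbb E\,\Phi(H)$.

Write $H^{uv\leftarrow y}$ for $H$ with cell $(u,v)$ set to $y$. Differentiating gives
$$\psi'(\lambda)=\frac1n\sum_{u,v}\mathbb E\Bigl[(\ell_u-h_u)(\ell_v-h_v)\bigl(\Phi(H^{uv\leftarrow1})-\Phi(H^{uv\leftarrow0})\bigr)\Bigr].$$
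For any function $g$ of the type of $u$, we have $\mathbb E[(\ell_u-h_u)g]=g(\text{light})-g(\text{heavy})$. Therefore $\psi'(\lambda)=n(\Gamma_1-\Gamma_0)$, where $\Gamma_y$ is the mixed difference of $\Phi$ on the following $2$-cube.

1. Draw a uniform row $u$, a uniform column $v$, all types, and the cells outside row $u$ and column $v$.
2. Using the column types, draw two versions of row $u$: one as if $u$ were light, and one as if it were heavy.
3. Using the row types, draw two such versions of column $v$.
4. Let $z_1$ and $z_2$ select the versions. Set cell $(u,v)$ to $y$ in all four matrices.

Let $T_1$ be the union of the two row versions, and $T_2$ the union of the two column versions. The set $T_1$ depends only on $u$, the column types and its own coins. The set $T_2$ depends only on $v$, the row types and its own coins. So they are independent.

Averaged over the column types, a row version contains a given cell of its row with probability at most $1/(\beta n)$. The same holds for columns. As $u$ and $v$ are uniform, the cube has density $2/(\beta n^2)$. Lemmas 6 and 7 give
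$$0.3\le\psi(1)-\psi(0)\le2n\left(\frac{128D}{\beta^3n^2}+\frac6n\right)^2+o(1).$$
Hence $D=\Omega(\beta^3n^{3/2})$.

### 4.2 The bound $n^2/(\alpha^5\log^6n)$

Set
$$r=\lceil2\log_2n\rceil,\qquad \Delta=\frac{2r^2}\beta,\qquad t=\frac\Delta n,\qquad \rho=\frac{4t^2}\beta=\frac{16r^4}{\beta^3n^2}. \tag{4}$$
Assume $t\le\beta$, since otherwise $n^2/\alpha^5=o(1)$.

We use two classical results, with sup norms taken on $[0,1]$.

- **Markov's polynomial inequality.** A polynomial $P$ of degree at most $r$ satisfies $\|P'\|_\infty\le2r^2\|P\|_\infty$.
- **Whitney's theorem, with Sendov's constant [Sen87].** Let $f$ be continuous on $[0,1]$. Suppose $\left|\sum_{j=0}^r(-1)^j\binom rjf(x+jy)\right|\le\omega$ whenever $0\le x\le x+ry\le1$. Then $\|f-P\|_\infty\le6\omega$ for some polynomial $P$ of degree less than $r$.

**Two priors.** On polynomials of degree less than $r$, the functional $P\mapsto P(1/\Delta)-P(0)$ has norm at most $2r^2/\Delta=\beta$. By the Hahn–Banach and Riesz theorems, it is represented by a signed measure $\sigma=\sigma^+-\sigma^-$ on $[0,1]$ with $\|\sigma\|_1\le\beta$. It vanishes on constants, so $\sigma^+$ and $\sigma^-$ have the same mass $m\le\beta/2$. Writing $\delta_x$ for a point mass, define
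$$\nu_0=\frac{\delta_0+\sigma^+}{1+m},\qquad \nu_1=\frac{\delta_{1/\Delta}+\sigma^-}{1+m}.$$
These probability measures agree on all polynomials of degree less than $r$.

**The graphs.** For $i\in\{0,1\}$, define $\mathcal D_i$ as follows. Each column $v$ independently draws $\theta_v\sim\nu_i$. Each row is independently a *hub* with probability $\beta$, and *ordinary* otherwise. Cell $(u,v)$ is included independently with probability
$$\frac{\theta_vt}{1-\beta}\quad\text{if $u$ is ordinary},\qquad \frac{(1-\theta_v)t}{\beta}\quad\text{if $u$ is a hub}. \tag{5}$$
Under $\mathcal D_0$, the hubs and the columns with $\theta_v\ne0$ form a cover, so $\mathcal D_0$ is small. The ordinary rows and the columns with $\theta_v=1/\Delta$ show that $\mathcal D_1$ is large.

**Switching one column.** Fix a column $v$ and all $\theta_w$ with $w\neq v$. The next construction changes $\theta_v$ without changing any cell of column $v$.

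Each row independently draws a hub version and an ordinary version of its cells outside column $v$, according to (5). It also draws a class. The class and a binary *switch* determine which version is used.

| Class | Probability | Entry in column $v$ | Switch off | Switch on |
|---|---|---|---|---|
| I | $t$ | 1 | hub | ordinary |
| II | $t$ | 0 | ordinary | hub |
| III | $\beta-t$ | 0 | hub | hub |
| IV | $1-\beta-t$ | 0 | ordinary | ordinary |

Suppose the switches are on independently with probability $\theta$. A row is then a hub with probability $\beta$. It is an ordinary neighbor of $v$ with probability $\theta t$, and a hub neighbor of $v$ with probability $(1-\theta)t$. This is exactly (5) with $\theta_v=\theta$.

Call the rows of classes I and II *special*. A *row cube* is obtained by fixing disjoint sets of rows $B_1,\dots,B_r$, fixing the switches of all other rows, and giving every row of $B_j$ the switch $z_j$.

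Let $T_j$ be the union of both versions of all special rows in $B_j$. These sets are independent. Each contains a given cell with probability at most $2t\cdot2t/\beta$. So every row cube is an $r$-cube of density $\rho$.

**Lemma 8.** Let $\Phi$ be any real function on $0/1$ matrices whose mixed difference on every row cube is at most $\omega$ in absolute value. Then
$$|\mathbb E_{\mathcal D_1}\Phi-\mathbb E_{\mathcal D_0}\Phi|\le12n\omega.$$

*Proof.* Fix $v$ and the other column parameters. Let $f(\theta)$ be the expectation of $\Phi$ when $\theta_v=\theta$. This function is continuous.

Given $0\le x\le x+ry\le1$, assign independent uniform labels in $[0,1]$ to the rows. Let $B_j$ consist of the rows with labels in $[x+(j-1)y,\,x+jy)$. Among the other rows, switch on exactly those with labels below $x$.

For fixed labels this is a row cube. Averaged over the labels, $\mathbb E\,\Phi(H(z))=f(x+|z|y)$. Thus $f$ satisfies the hypothesis of Whitney's theorem, and is within $6\omega$ of a polynomial of degree less than $r$.

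It follows that $\left|\int f\,d\nu_1-\int f\,d\nu_0\right|\le12\omega$. Now replace $\nu_0$ by $\nu_1$ one column at a time. ∎

In Lemma 6 we have $4\rho D/\eta^2=256r^6D/(\beta^5n^2)$. If this were at most $1/4$, Lemma 8 would apply with $\omega=2/n^2$, contradicting Lemma 7. Hence $D=\Omega(\beta^5n^2/r^6)$.

Since $D=s\ln2+10\ln n$, this and Section 4.1 prove Theorem 2. ∎

## 5. Simple graphs: proof of Theorem 3

Keep the parameters (4) and the distributions $\mathcal D_0,\mathcal D_1$. In the range of Theorem 3 we have $t\le\beta$. Put $\eta=\beta/r$, and use the following stream.

1. Insert a uniform matrix $X\in\{0,1\}^{n\times n}$.
2. Let $W$ be the union of independent $\eta$-random patterns $W^1,\dots,W^r$.
3. Delete the visible cells of $X\setminus H$, in a fixed order.

This stream is simple, and its final graph equals $X\cap H$ on the visible cells. Let $\Phi(H)$ now denote its acceptance probability. Lemmas 7 and 8 still apply, so it remains to bound mixed differences on row cubes.

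### 5.1 Removing a few random cells

**Lemma 9.** Let $X$, $W$ and $R$ be independent, where:

- $X$ is a random $0/1$ matrix with weights $w_e$ from Lemma 5;
- $W$ is an $\eta$-random pattern;
- $R$ contains each cell $e$ independently with probability $\pi_e$.

Let $\kappa$ be the largest column sum of $\pi$. The $\ell_1$ distance between the laws of $(W,(X\setminus R)|_W)$ and $(W,X|_W)$ is at most
$$3\Bigl(\sum_e\pi_e\,\mathbb E\,w_e(W)\Bigr)^{1/2}+3\kappa\sqrt{n/\eta}.$$

*Proof.* Suppose we add each column to $W$ independently with probability at most $\kappa$. The KL divergence from the original law is at most $\kappa^2/\eta$ per column, since KL divergence is at most $\chi^2$ divergence. So the law of $W$ changes in $\ell_1$ by at most $\zeta:=\kappa\sqrt{2n/\eta}$.

For a matrix $Y$ on the visible cells, define
$$\Psi(W,R,Y)=(W\cup J,\ Y|_{W\cup J}),$$
where $J$ is the set of columns containing a visible cell $e\in R$ with $Y_e=1$. We make three comparisons.

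*First, take $Y=(X\oplus R)|_W$.* Without changing $W\cup J$, we may let $J$ be all columns that meet $R\setminus X$ in a row outside $W$. On the cells that remain visible, $X\oplus R=X\setminus R$. Condition on $X$, on $R\cap X$, and on the rows of $W$. Then $X\setminus R$ is fixed, and columns join $J$ independently with probability at most $\kappa$. So the output of $\Psi$ is within $\zeta$ of $(W,(X\setminus R)|_W)$.

*Second, take $Y=X|_W$.* Condition on $X$ and the rows of $W$. The same argument shows that the output is within $\zeta$ of $(W,X|_W)$.

*Third, compare these two choices of $Y$.* Fix $W$ and $R$, and apply Lemma 5 with $T=R$. The law $Q$ there is invariant under flipping $R$. So the laws of $X|_W$ and $(X\oplus R)|_W$ are within $2\bigl(2\sum_{e\in R}w_e(W)\bigr)^{1/2}$. Applying $\Psi$ cannot increase this distance.

Average the last bound using Jensen's inequality, and add the three bounds. ∎

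### 5.2 An XOR lemma

Norms of functions on the finite sets $\Omega_j$ and their products are taken with respect to uniform probability measure. A *density* is a nonnegative function with mean one.

**Lemma 10.** There are absolute constants $\varepsilon,D_0>0$ such that the following holds with $D=s+D_0$. Let $K_j:\mathbb R^{\Omega_j}\to\ell_1(O_j)$, for $1\le j\le r$, be linear maps with each $O_j$ finite. Suppose that

- $\|K_jf\|_1\le2\,\mathbb E|f|$ for all $f$, and
- $\|K_jf\|_1\le\varepsilon$ for every density $f\le e^D$.

Then every partition of $\prod_j\Omega_j$ into at most $2^s$ sets $A_m$ satisfies
$$\sum_m\|(K_1\otimes\dots\otimes K_r)\mathbf 1_{A_m}\|_1\le\varepsilon^{-2}2^{-r}.$$

*Proof.* We choose $\varepsilon$ at the end. Put
$$D_0=1+4\ln(1/\varepsilon),\qquad\gamma=\frac{\ln(1/\varepsilon)}{D-1}\le\frac14,\qquad q=1+\gamma,\qquad p=1+2\gamma.$$

*One factor.* Let $f\ge0$ with $\|f\|_q\le1$. Write $f=f_0+f_1$, where $f_0=f\cdot\mathbf 1[f\le e^{D-1}]$. Both $f_0+1-\mathbb Ef_0$ and the constant $1$ are densities bounded by $e^D$. Hence $\|K_jf_0\|_1\le2\varepsilon$. Also $\mathbb Ef_1\le e^{-\gamma(D-1)}\mathbb Ef^q\le\varepsilon$, so $\|K_jf_1\|_1\le2\varepsilon$. Splitting a general $f$ into its positive and negative parts gives
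$$\|K_jf\|_1\le8\varepsilon\|f\|_q. \tag{6}$$

*A vector-valued version.* Let $g$ be symmetric $p$-stable, with characteristic function $e^{-|x|^p}$. For $0<y<p$, the standard moment formula is
$$\mathbb E|g|^y=\frac{2^y\,\Gamma(\frac{1+y}2)\,\Gamma(1-y/p)}{\sqrt\pi\,\Gamma(1-y/2)}.$$
This is $\Theta(1/(p-y))$, uniformly for $1\le y<p\le3/2$. Hence $\|g\|_q\le C_0\|g\|_1$ for an absolute constant $C_0\geq1$.

Let $F$ be a function on $\Omega_1\times\Omega'$, with $\Omega'$ finite. Using independent copies $g_{x'}$ of $g$, put
$$G(x)=|\Omega'|^{-1/p}\sum_{x'}g_{x'}F(x,x').$$
By stability, $G(x)$ is distributed as $\|F(x,\cdot)\|_p\,g$. Likewise $(K_1G)(o)$ is distributed as $\|(K_1F)(o,\cdot)\|_p\,g$, where $K_1$ acts on the first argument. Apply (6) to $G$, take expectations, and use Jensen's inequality:
$$\|g\|_1\sum_o\|(K_1F)(o,\cdot)\|_p\le8\varepsilon\|g\|_q\bigl(\mathbb E_x\|F(x,\cdot)\|_p^q\bigr)^{1/q}.$$
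Since $q\le p$, this gives
$$\sum_o\|(K_1F)(o,\cdot)\|_p\le8C_0\varepsilon\|F\|_p.$$

*All factors.* Apply the last inequality to one coordinate at a time. With $\varepsilon=1/(16C_0)$, we get
$$\|(K_1\otimes\dots\otimes K_r)F\|_1\le2^{-r}\|F\|_p.$$
Finally, by concavity, $\sum_m\|\mathbf 1_{A_m}\|_p\le2^{s(1-1/p)}\le e^{2\gamma s}\le\varepsilon^{-2}$. ∎

### 5.3 Completing the proof

Fix a row cube and the algorithm's coins. Condition on $X$ and $H$ in the rows outside $B_1,\dots,B_r$. Let $X_j$ be the restriction of $X$ to the rows $B_j$. The state after the insertions partitions the values of $(X_1,\dots,X_r)$ into at most $2^s$ sets $A_m$.

Let $\mathbf o_j$ consist of $W^j$ and the restriction of $(X\setminus H(z))|_{W^j}$ to the rows $B_j$. These observations determine the deletion phase. Given $X$ and $z$ they are independent, and the law of $\mathbf o_j$ depends only on $X_j$ and $z_j$. Define
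$$(K_jf)(o)=\mathbb E_{X_j}\Bigl[f(X_j)\bigl(\Pr[\mathbf o_j=o\mid X_j,z_j=0]-\Pr[\mathbf o_j=o\mid X_j,z_j=1]\bigr)\Bigr].$$
The conditional mixed difference is at most $\sum_m\|(\bigotimes_jK_j)\mathbf 1_{A_m}\|_1$ in absolute value. The first hypothesis of Lemma 10 is immediate.

For the second hypothesis, put $D=s+D_0$ and let $X_j$ have density $f\le e^D$. Then $\|K_jf\|_1$ is the distance between the laws of $\mathbf o_j$ for the two values of $z_j$. Extend $X_j$ to a full matrix by independent uniform entries. Its entropy is at least $n^2\ln2-D$, so Lemma 5 applies.

Condition on the classes of the rows in $B_j$. Also condition on the set $C$ of cells of $H$ in these rows that lie in column $v$ or in a nonspecial row. Neither depends on $z_j$.

For either value of $z_j$, the block of $H$ is $C\cup R$, where $R$ has independent cells. Their probabilities $\pi_e$ are at most $t/\beta$ in special rows and zero elsewhere. Lemma 9 compares $\mathbf o_j$ with the observation obtained by replacing $R$ with the empty set. That observation does not depend on $z_j$.

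Averaged over the classes, $\mathbb E\pi_e\le\rho$ and $\mathbb E\kappa\le n\rho$. By Lemmas 5 and 9 and Jensen's inequality,
$$\|K_jf\|_1\le\frac{6\sqrt{\rho D}}\eta+\frac{6\rho n^{3/2}}{\sqrt\eta}=24\sqrt{\frac{r^6D}{\beta^5n^2}}+\frac{96\,r^{9/2}}{\beta^{7/2}\sqrt n}.$$
The last term is $o(1)$ when $\alpha=O(n^{1/7}/\log^2n)$.

Suppose $D\le c\beta^5n^2/r^6$ for a small enough constant $c$. Then Lemma 10 applies, and every row cube has mixed difference $O(2^{-r})=O(n^{-2})$. By Lemma 8, the expectations of $\Phi$ under $\mathcal D_0$ and $\mathcal D_1$ differ by $O(1/n)$. This contradicts Lemma 7.

Hence $s=\Omega(n^2/(\alpha^5\log^6n))$. ∎

## References

- **[AKL17]** S. Assadi, S. Khanna, Y. Li. On estimating maximum matching size in graph streams. SODA 2017. arXiv:1701.04364.
- **[AKLY16]** S. Assadi, S. Khanna, Y. Li, G. Yaroslavtsev. Maximum matchings in dynamic graph streams and the simultaneous communication model. SODA 2016.
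- **[AS22]** S. Assadi, V. Shah. An asymptotically optimal algorithm for maximum matching in dynamic streams. ITCS 2022.
- **[CCE+16]** R. Chitnis, G. Cormode, H. Esfandiari, M. Hajiaghayi, A. McGregor, M. Monemizadeh, S. Vorotnikova. Kernelization via sampling with applications to finding matchings and related problems in dynamic graph streams. SODA 2016.
- **[DK20]** J. Dark, C. Konrad. Optimal lower bounds for matching and vertex cover in dynamic graph streams. CCC 2020. arXiv:2005.11116.
- **[HLY19]** K. Hosseini, S. Lovett, G. Yaroslavtsev. Optimality of linear sketching under modular updates. CCC 2019.
- **[KKP18]** J. Kallaugher, M. Kapralov, E. Price. The sketching complexity of graph and hypergraph counting. FOCS 2018. arXiv:1808.04995.
- **[KMNT20]** M. Kapralov, S. Mitrović, A. Norouzi-Fard, J. Tardos. Space efficient approximation to maximum matching size from uniform edge samples. SODA 2020.
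- **[McG26]** A. McGregor. Maximum matching size for bounded arboricity graphs in the dynamic graph stream model using $\tilde O(n^{2/3})$ space. arXiv:2609.19136.
- **[MZ39]** J. Marcinkiewicz, A. Zygmund. Quelques inégalités pour les opérations linéaires. Fund. Math. 32, 1939.
- **[PR07]** M. Parnas, D. Ron. Approximating the minimum vertex cover in sublinear time and a connection to distributed algorithms. Theoret. Comput. Sci. 381, 2007.
- **[RO26]** Constant-factor matching-size estimation in random-order streams. arXiv:2611.21294.
- **[RRSS09]** S. Raskhodnikova, D. Ron, A. Shpilka, A. Smith. Strong lower bounds for approximating distribution support size and the distinct elements problem. SIAM J. Comput. 39, 2009.
- **[Sen87]** B. Sendov. On the theorem and constants of H. Whitney. Constr. Approx. 3, 1–11, 1987.
- **[Sha26]** V. Shah. Sublinear-time lower bounds for approximating matching size using non-adaptive queries. arXiv:2602.14326.
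- **[SSS95]** J. Schmidt, A. Siegel, A. Srinivasan. Chernoff–Hoeffding bounds for applications with limited independence. SIAM J. Discrete Math. 8, 1995.
- **[Yu22]** H. Yu. Strong XOR lemma for communication with bounded rounds. FOCS 2022. arXiv:2208.11152.
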